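\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\CA{{\mathcal{A}}}
\def\CD{{\mathcal{D}}}
\def\CL{{\mathcal{L}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\BC{{\mathbf{C}}}
\def\BG{{\mathbf{G}}}
\def\BQ{{\mathbf{Q}}}
\def\BR{{\mathbf{R}}}
\def\BZ{{\mathbf{Z}}}
\def\bw{{\mathbf{w}}}
\def\tw{{\boldsymbol{\pi}}}
\def\tM{{\tilde{M}}}
\def\reg{{\mathrm{reg}}}
\def\GL{\operatorname{GL}\nolimits}
\def\Rib{\operatorname{Rib}\nolimits}
\def\Ree{\operatorname{Re}\nolimits}
\def\Sep{\operatorname{Sep}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Periodic braids and eigenspaces]{Periodic braids, eigenspaces and Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
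We prove an equivariant version of Deligne's $K(\pi,1)$ theorem for simplicial
arrangements, in which the symmetries are allowed to involve complex scalars.
It implies the conjectures of Brou\'e-Michel and Digne-Michel on roots of the
full twist, in their twisted and parabolic form: the non-extendable roots of a
given order are conjugate, and their centralizer is the braid group of the
relative complex reflection group. The proof does not use the classification
of finite Coxeter groups. As a consequence, the Deligne-Lusztig variety proposed
for Brou\'e's abelian defect group conjecture is unique up to universal
homeomorphism.
\end{abstract}

\maketitle
\section*{Introduction}

In \cite{De1}, Deligne showed that the complement $M$ of a complexified
simplicial arrangement has a contractible universal cover. We show that the
contraction can be made equivariant for any finite group of lifts of maps
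$z\mapsto e^{it}g(z)$, where $g$ is a real symmetry of the arrangement
(Theorem \ref{main}). We deduce the conjectures of Brou\'e-Michel and
Digne-Michel on roots of the full twist, for all finite Coxeter groups, all
diagram automorphisms and all parabolic types (Theorem \ref{conjectures}).

\medskip
These conjectures come from the geometric form of Brou\'e's abelian defect group
conjecture \cite{Br,BrMa}. For a finite reductive group, the derived equivalence
should be given by the cohomology of a Deligne-Lusztig variety. The relative Weyl
group is a complex reflection group $W_\zeta$, attached to a root of unity
$\zeta$, and it should enter through an action of its braid group. For a Coxeter
torus, that braid group is cyclic and the Frobenius map supplies the action.
This is the setting of Lusztig \cite{Lu} and of Bonnaf\'e and Rouquier
\cite{BonRou}.

In general, let $B$ be the braid group of the Weyl group $(W,S)$, let $\phi$ be
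the diagram automorphism, and let $\tw_I$ be the full twist of $I\subset S$.
Brou\'e and Michel \cite{BrMi} (for $I=\emptyset$) and Digne and Michel
\cite{DiMi2} attach a variety to every positive ribbon $b$ such that
$$(b\phi)^d=(\tw_I^{-1}\tw_S)^k\phi^d .$$
The solutions relevant to principal blocks are those that cannot be extended to
a smaller set $I$. Put $\zeta=e^{2\pi ik/d}$. The conjectures are the following.
\begin{itemize}
\item[(A)] The non-extendable solutions are all conjugate.
\item[(B)] The centralizer of such a solution in the group of ribbons is the
braid group of $W_\zeta$.
\end{itemize}
For $I=\emptyset$, they are stated in \cite{BrMi}, \cite{BeDiMi} and
\cite[\S 2]{DiMi1}. For the parabolic forms, see \cite[\S 9]{DiMi2} and the
introduction of \cite{Et}.

When $\phi=1$ and $I=\emptyset$, both are theorems of Bessis
\cite[Theorem 12.4]{Be2}. His proof goes through the dual braid monoid and applies
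to well-generated complex reflection groups (see \cite{Ga} for the other ones).
Several cases were treated in \cite{BeDiMi,DiMi1,DiMi2}. The twisted and
parabolic statements are recorded as conjectures in the recent work of Eteve
\cite{Et}, who proves the disjointness of the cohomology for one well-chosen
solution.

We prove (A) and (B) in general. In fact we classify all solutions, extendable or
not, and determine their centralizers (Theorem \ref{periodic}). We do the same for
the roots of a product of nested full twists (Theorem \ref{good}). These include
the good elements of \cite{GeMi}, which exist in every conjugacy class of $W$.

\smallskip
The difficulty is that the usual combinatorial models of $M$ separate real and
imaginary parts, so that they do not see the rotations $z\mapsto e^{it}z$ (a
model carrying rotations of order $4$ is given in \cite{DeFa}). We use instead
the space of monotone paths in Deligne's lattice, on which rotations act by
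translating the parameter. Spaces of this kind, and their contraction by lattice
operations, come from Garside theory: see Bestvina \cite{Bes}, Bessis \cite{Be1}
and Haettel \cite{Ha}. A point $z\in M$ defines a path, which lists the chambers
met by $\Ree(e^{i\theta}z)$, as in \cite{BrMi,HeNi}. Not every path is of this
form. The new step is a way back: the first Fourier coefficient of an arbitrary
monotone path lies in $M$ (Proposition \ref{fourier}). The reason is the simplest
case of the Sturm-Hurwitz theorem on sign changes.

\medskip
The consequences for Deligne-Lusztig varieties are drawn in \S\ref{secDL}. We do
not prove here the two further steps of Brou\'e's programme, namely the Hecke
relations for the braid group action and the derived equivalence.

\tableofcontents

\section{Preliminaries}
This section fixes notation and collects known results.

\subsection{Simplicial arrangements}
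\label{secarr}
\subsubsection{}
Let $V$ be a non-zero finite dimensional real vector space and let $\CA$ be a
finite set of linear hyperplanes of $V$. We assume $\CA$ is {\it simplicial}:
each chamber is the open cone spanned by a basis of $V$. For $H\in\CA$, we fix a
linear form $\alpha_H$ with kernel $H$. We denote by $\Sep(C,C')$ the set of
hyperplanes separating two chambers $C$ and $C'$. We put
$$M=\{z\in \BC\otimes V~|~\alpha_H(z)\ne0\text{ for all }H\in\CA\},\qquad
U_C=\{z~|~\Ree z\in C\}.$$
Each $U_C$ is a convex open subset of $M$.

Let $\tM\to M$, $z\mapsto\bar z$, be the universal cover. Multiplication by $e^{it}$
lifts to a one-parameter group $(\rho_t)_{t\in\BR}$ of homeomorphisms of $\tM$.
Let $\Sigma_0$ be the group of all lifts to $\tM$ of the elements of $\GL(V)$ that
preserve $\CA$. It commutes with the $\rho_t$, and it contains $\rho_t$ exactly
when $t\in\pi\BZ$. We put
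$$\Sigma=\{g\rho_t~|~g\in\Sigma_0,\ t\in\BR\}.$$

\subsubsection{}
Let $\CL$ be the set of connected components of the inverse images in $\tM$ of the
sets $U_C$. We denote by $\bar x$ the chamber below $x\in\CL$ and we put
$\Delta x=\rho_\pi(x)$. Let $\le$ be the transitive closure of the relation
``$\rho_t(x)$ meets $y$ for some $t\in[0,\pi]$''. The group $\Sigma_0$ acts on
$\CL$. This action preserves $\le$ and commutes with $\Delta$.

For $H\in\CA$, choose a continuous function $a_H:\tM\to\BR$ such that $a_H(z)$ is
an argument of $\alpha_H(\bar z)$. We have $a_H(\rho_tz)=a_H(z)+t$. For $x\in\CL$,
there is an integer $m_H(x)$ such that $|a_H-\pi m_H(x)|<\pi/2$ on $x$. The
following properties are immediate.
\begin{itemize}
\item The sign of $\alpha_H$ on $\bar x$ is $(-1)^{m_H(x)}$, and
$m_H(\Delta x)=m_H(x)+1$.
\item If $x\le y$, then $m_H(x)\le m_H(y)$. If equality holds for all $H$, then $x=y$.
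\end{itemize}
In particular, $\le$ is a partial order.

\subsubsection{}
Let $\CD^+$ be the category whose objects are the chambers, generated by arrows
$u(C,C'):C\to C'$, with relations $u(C,C)=1$ and
$$u(C,C')u(C',C'')=u(C,C'')\quad\text{if }\Sep(C,C')\cap\Sep(C',C'')=\emptyset.$$
Arrows are composed from left to right. Let $\CD$ be the enveloping groupoid.

The triples $(t,z,e^{it}z)$ with $0<t<\pi$, $z\in U_C$ and $e^{it}z\in U_{C'}$ form
a space homeomorphic to $(0,\pi)\times C\times C'$. So the corresponding arcs
define a single homotopy class of paths from $U_C$ to $U_{C'}$. The next theorem is
proved in \cite[\S 1 and \S 4]{De1}; see also \cite{Sa} for (a).

\begin{thm}[Deligne]
\label{deligne}
\begin{itemize}
\item[(a)] Sending $u(C,C')$ to this class is an equivalence from $\CD$ to the
fundamental groupoid of $M$, and $\CD^+$ embeds in $\CD$. Thus $\CL$ is identified
with the set of arrows of $\CD$ with a given source, and $x\le y$ if and only if
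$x^{-1}y\in\CD^+$.
\item[(b)] The ordered set $\CL$ is a lattice.
\item[(c)] Given $x,y\in\CL$, we have $y\le\Delta^nx$ for $n$ large enough.
\end{itemize}
\end{thm}

\subsection{Braid groups}
\label{secbraid}
\subsubsection{}
Let $(W,S)$ be a finite Coxeter system, acting on the real vector space $V$ with basis
the simple roots, which are taken of length $1$. Let $\phi$ be a diagram automorphism,
viewed as an isometry of $V$ that permutes the simple roots. Given $I\subset S$, we
denote by
\begin{itemize}
\item $\Pi_I$ the corresponding set of simple roots,
\item $W_I$ the parabolic subgroup and $w_I$ its longest element,
\item $N_I=\{w\in W~|~w(\Pi_I)=\Pi_I\}$, a complement to $W_I$ in $N_W(W_I)$,
\item $X_I$ the fixed space of $W_I$ and $C_I$ the face of the fundamental chamber
that is open in $X_I$,
\item $\CA_I$ the set of traces on $X_I$ of the reflecting hyperplanes not
containing $X_I$,
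\item $M_I$ the complexified complement of $\CA_I$.
\end{itemize}
For $I\ne S$, the arrangement $\CA_I$ is simplicial, since its chambers are faces of
chambers of $W$. The stabilizer in $W$ of a point of $M_I$ is $W_I$. Hence $N_I$ acts
freely on $M_I$.

Let $B^+\subset B$ be the braid monoid and the braid group of $W$, and let
$w\mapsto\bw$ be the canonical section $W\to B^+$. We identify $S$ with its lift. Let
$B_I$ be the subgroup generated by $I$ and let $\tw_I=\bw_I^2$, a central element of
$B_I$. A braid is {\it pure} if its image in $W$ is trivial.

\subsubsection{}
A {\it positive ribbon} $I\to J$ is an element $b\in B^+$ such that $b^{-1}Ib=J$
and no element of $I$ is a left divisor of $b$. It is {\it reduced} if $b=\bw$ for
some $w\in W$. The reduced ribbons $I\to J$ are the $\bw$ with $w(\Pi_J)=\Pi_I$.

The positive ribbons form a Garside category $\Rib^+$ \cite[\S 5]{DiMi2}, \cite{Go2}.
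We use two consequences of this. First, $\Rib^+$ is presented by the reduced ribbons,
with a relation expressing the lift of $ww'$ as $\bw\bw'$ whenever
$l(ww')=l(w)+l(w')$. Second, the enveloping groupoid $\Rib$ maps faithfully to $B$.
We view the sets $\Rib(I,J)$ as subsets of $B$ and call their elements {\it ribbons}.
We have $\Rib(\emptyset,\emptyset)=B$.

A {\it $\phi$-ribbon} is a pair $(I,b)$ with $b\in\Rib(I,\phi(I))$. The element
$b\phi$ of $B\rtimes\langle\phi\rangle$ then normalizes $I$. Its image $g\in W\phi$
satisfies $g(\Pi_I)=\Pi_I$, and we call $g$ the {\it image} of $(I,b)$. The
{\it conjugates} of $(I,b)$ are the pairs $(J,x^{-1}b\phi(x))$ with $x\in\Rib(I,J)$.

\begin{lemma}
\label{ribbons}
Let $I\ne S$, and apply \S\ref{secarr} to $\CA_I$.
\begin{itemize}
\item[(a)] The set $\CL$ is identified with the set of ribbons with source $I$, in
such a way that $x\le y$ if and only if $x^{-1}y$ is a positive ribbon. We have
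$\Delta^2x=\tw_I^{-1}\tw_S\,x$.
\item[(b)] Let $g\in W\phi$ with $g(\Pi_I)=\Pi_I$. The lifts of $g|_{X_I}$ to $\tM_I$
correspond bijectively to the $\phi$-ribbons $(I,b)$ with image $g$. The lift
attached to $(I,b)$ acts on $\CL$ by $x\mapsto b\phi(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
A face of a chamber of $W$ can be written uniquely as $wC_J$ with $w(\Pi_J)$
consisting of positive roots. It spans $X_I$ if and only if $w(\Pi_J)=\Pi_I$. So
$\bw\mapsto wC_J$ is a bijection from the reduced ribbons with source $I$ to the
chambers of $\CA_I$.

For such a $w$, the reflecting hyperplanes separating $C_\emptyset$ from
$wC_\emptyset$ are those separating $C_I$ from $wC_J$. Hence, if $\bw':J\to K$ is a
second reduced ribbon, then $l(ww')=l(w)+l(w')$ if and only if $\Sep(C_I,wC_J)$ and
$\Sep(wC_J,ww'C_K)$ are disjoint. We obtain a functor $\CD^+\to\Rib^+$ that sends
$wC_J$ to $J$ and $u(wC_J,w'C_{J'})$ to the lift of $w^{-1}w'$.

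This functor is bijective on the generators with a given source, and on those with a
given target, and it matches the relations. So it is a covering, and so is
$\CD\to\Rib$. The first assertion of (a) now follows from Theorem \ref{deligne}(a).
The second one holds because $u(wC_J,-wC_J)$ is sent to $\bw_J^{-1}\bw_S$.

The functor carries the action of $g$ on $\CD$ to the action of $\phi$ on $\Rib$. A
lift of $g|_{X_I}$ is determined by the image of $1\in\CL$, which can be any element
above $gC_I$. This gives (b).
\end{proof}

We use the same letter for $b\phi$ and for the corresponding element of $\Sigma_0$.
Applying (b) to the trivial diagram automorphism, we see that $\Rib(I,I)$ is the group
of all lifts of elements of $N_I$. It acts freely on $\tM_I$, its pure elements form
$\pi_1(M_I)$, and $\tw_I^{-1}\tw_S=\rho_{2\pi}$.

\subsection{Eigenspaces}
Let $\zeta$ be a root of unity. A {\it maximal $\zeta$-eigenspace} is a maximal element
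of the set of subspaces $\ker(g-\zeta)\subset\BC\otimes V$, for $g\in W\phi$. The next
theorem is taken from \cite[\S 6]{Sp} and \cite{LeSp}.

\begin{thm}[Springer, Lehrer-Springer]
\label{springer}
The maximal $\zeta$-eigenspaces are conjugate under $W$. If $E$ is one of them, then
$W_\zeta=N_W(E)/C_W(E)$ acts on $E$ as a complex reflection group. Its reflecting
hyperplanes are the traces on $E$ of the reflecting hyperplanes of $W$ that do not
contain $E$.
\end{thm}

By definition, the braid group of $W_\zeta$ is the fundamental group of the quotient by
$W_\zeta$ of the complement of these hyperplanes in $E$.

\section{Monotone paths}

\begin{quotation}
\noindent{\bf Notation:} {\it In this section, $\CA$ is any simplicial arrangement and
$\Gamma$ is a finite subgroup of $\Sigma$.}
\end{quotation}

We first contract a space of paths in $\CL$, and then carry the contraction over to $\tM$.

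\subsection{The lattice of paths}
\subsubsection{}
Let $\CP$ be the set of order-preserving maps $c:\BR\to\CL$ such that
$$c(\theta+\pi)=\Delta c(\theta)$$
and such that $c$ is constant on some interval $[\theta,\theta+\varepsilon)$, for every
$\theta$. The function $\sum_Hm_H\circ c$ increases at each jump of $c$. So $c$ is a step
function with at most $|\CA|$ jumps modulo $\pi$.

By Theorem \ref{deligne}(b), the set $\CP$ is a lattice for the pointwise order. We put
$(\tau_tc)(\theta)=c(\theta+t)$. The group $\Sigma$ acts on $\CP$ by
$$(g\rho_t\cdot c)(\theta)=g\bigl(c(\theta+t)\bigr).$$
This is well defined because $\rho_\pi$ acts on $\CL$ by $\Delta$. The action is by
lattice automorphisms that commute with the $\tau_t$.

\subsubsection{}
Given $c,c'\in\CP$, we put
$$\delta(c,c')=\inf\{t>0~|~\tau_{-t}c\le c'\le\tau_tc\}.$$
This is finite. Indeed, if $c'(\pi)\le\Delta^nc(0)$, then $c'\le\tau_{n\pi}c$, and such an
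$n$ exists by Theorem \ref{deligne}(c); the other inequality is obtained by exchanging
$c$ and $c'$. It is now clear that $\delta$ is a metric on $\CP$. We have
$\delta(\tau_sc,\tau_tc)\le|s-t|$ and
$$\delta(c_1\vee c_2,c_1'\vee c_2')\le\max\bigl(\delta(c_1,c_1'),\delta(c_2,c_2')\bigr),$$
and the same inequality holds for $\wedge$.

\begin{lemma}
\label{contractP}
The space $\CP$ has a $\Gamma$-equivariant contraction onto a point $c_0$ fixed by $\Gamma$.
\end{lemma}

\begin{proof}
The set $\CP$ is not empty (see \S\ref{secPsi}). Let $c_0$ be the join of a
$\Gamma$-orbit. It is fixed by $\Gamma$. For $0\le t<\infty$, we put
$$h(c,t)=(c\vee\tau_{-t}c_0)\wedge\tau_tc_0 .$$
This is continuous in $(c,t)$ and $\Gamma$-equivariant in $c$. We have $h(c,0)=c_0$, and
$h(c,t)=c$ as soon as $t>\delta(c,c_0)$. So $h$ extends continuously to
$\CP\times[0,\infty]$, by $h(c,\infty)=c$.
\end{proof}

\subsection{Comparison with $M$}
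\subsubsection{From points to paths}
\label{secPsi}
Let $z\in\tM$. For $\theta$ outside a discrete subset of $\BR$, the point $\rho_\theta z$
belongs to an element of $\CL$. We denote by $\Psi(z)(\theta)$ the element of $\CL$ that
contains $\rho_{\theta+\varepsilon}z$ for all small $\varepsilon>0$. By definition of
$\le$ and $\Delta$, we have $\Psi(z)\in\CP$.

\begin{lemma}
\label{Psi}
The map $\Psi:\tM\to\CP$ is continuous and $\Sigma$-equivariant.
\end{lemma}

\begin{proof}
Equivariance is clear. Fix $z$ and $\varepsilon>0$. Choose a subset $\Theta\subset\BR$,
stable under translation by $\pi$ and finite modulo $\pi$, that meets every closed interval
of length $\varepsilon$ and contains no jump of $\Psi(z)$. The elements of $\CL$ are open in
$\tM$. So, for $z'$ close to $z$, the paths $\Psi(z')$ and $\Psi(z)$ agree on $\Theta$. Since
they are monotone, we get $\delta(\Psi(z),\Psi(z'))\le\varepsilon$.
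\end{proof}

Let $c\in\CP$ and $H\in\CA$. The function $m_H\circ c$ is non-decreasing, and it increases by
$1$ when $\pi$ is added to the variable. So there is a unique real number $a_H(c)$ such that
\begin{equation}
\label{step}
m_H(c(\theta))=\left\lfloor\frac{\theta+a_H(c)}{\pi}+\frac12\right\rfloor .
\end{equation}
We have $a_H(\Psi(z))=a_H(z)$.

\subsubsection{From paths to points}
An element of $\Gamma$ lifts a map $e^{it}g$, where $g\in\GL(V)$ is determined up to sign. The
elements $g$ that occur form a finite group $\Gamma_0$ containing $-1$. Fix a
$\Gamma_0$-invariant Euclidean norm on $V$. For $x\in\CL$, let $p(x)\in\bar x$ be the sum of the
unit vectors on the edges of the chamber $\bar x$. We define
$$\Phi(c)=\int_0^\pi e^{-i\theta}\,p(c(\theta))\,d\theta\ \in\ \BC\otimes V .$$
Since $p(\Delta x)=-p(x)$, the integrand has period $\pi$.

\begin{prop}
\label{fourier}
The map $\Phi$ is continuous and $\Gamma$-equivariant, and we have
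$$\Ree\bigl(e^{-ia_H(c)}\alpha_H(\Phi(c))\bigr)>0\quad\text{for all }c\in\CP
\text{ and }H\in\CA.$$
In particular, $\Phi(\CP)\subset M$. For every $z\in\tM$, the segment from $\bar z$ to
$\Phi(\Psi(z))$ is contained in $M$.
\end{prop}

\begin{proof}
If $\delta(c,c')<\varepsilon$, then $c$ and $c'$ agree at every point whose distance to the
jumps of $c$ exceeds $\varepsilon$. So they agree outside a subset of $[0,\pi]$ of measure at
most $2\varepsilon|\CA|$. As $p$ takes finitely many values, $\Phi$ is continuous.
Periodicity of the integrand gives $\Phi(\tau_tc)=e^{it}\Phi(c)$, and equivariance follows from
the choice of the norm.

Put $a=a_H(c)$. By (\ref{step}), we have $\alpha_H(p(c(\theta)))>0$ when $|\theta+a|<\pi/2$.
Integrating over that interval, we obtain
$$\Ree\bigl(e^{-ia}\alpha_H(\Phi(c))\bigr)=
\int_{-a-\pi/2}^{-a+\pi/2}\cos(\theta+a)\,\alpha_H\bigl(p(c(\theta))\bigr)\,d\theta>0 .$$
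If $c=\Psi(z)$, then $e^{-ia}\alpha_H(\bar z)$ is a positive real number. So
$e^{-ia}\alpha_H$ has positive real part on the whole segment from $\bar z$ to $\Phi(c)$.
\end{proof}

\subsection{Fixed points}

\begin{thm}
\label{main}
Let $\CA$ be a simplicial arrangement and let $\Gamma$ be a finite subgroup of $\Sigma$. Then $\tM$
has a $\Gamma$-equivariant contraction onto a point. In particular, $\tM^\Gamma$ is non-empty and
contractible.
\end{thm}

\begin{proof}
To $z\in\tM$, we attach the following path in $M$. It first runs along the segment from $\bar z$ to
$\Phi(\Psi(z))$. It then follows $\Phi(h(\Psi(z),t))$, as $t$ decreases from $\infty$ to $0$. By
Lemmas \ref{contractP} and \ref{Psi} and Proposition \ref{fourier}, this defines a
$\Gamma$-equivariant homotopy $\tM\times[0,1]\to M$ from the covering map to the constant map with
value $\Phi(c_0)$.

Lift it to a homotopy $K:\tM\times[0,1]\to\tM$ starting at the identity. For $\gamma\in\Gamma$, the map
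$(z,s)\mapsto\gamma^{-1}K(\gamma z,s)$ is a second such lift. So it is equal to $K$, and $K$ is
equivariant. Finally, $K(-,1)$ maps the connected space $\tM$ to a fibre of the covering. Hence it is
constant, and its value is fixed by $\Gamma$.
\end{proof}

\begin{cor}
\label{eigen}
Let $g\in\GL(V)$ be an element of finite order that preserves $\CA$, let $\zeta$ be a root of unity, and
let $E^\reg=M\cap\ker(g-\zeta)$.
\begin{itemize}
\item[(a)] The map $\zeta^{-1}g$ has a lift of finite order to $\tM$ if and only if
$E^\reg\ne\emptyset$. These lifts then form a single conjugacy class under $\pi_1(M)$.
\item[(b)] If $\sigma$ is such a lift, then $\tM^\sigma$ is a connected component of the inverse image of
$E^\reg$. The space $E^\reg$ is aspherical, and $\pi_1(E^\reg)$ maps isomorphically onto the centralizer
of $\sigma$ in $\pi_1(M)$.
\end{itemize}
\end{cor}

\begin{proof}
Let $Y$ be the inverse image of $E^\reg$ in $\tM$. A point $y\in Y$ is fixed by exactly one lift
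$\sigma_y$ of $\zeta^{-1}g$, and $\sigma_y$ is a locally constant function of $y$. It has finite order,
since a deck transformation with a fixed point is trivial.

Conversely, let $\sigma$ be a lift of finite order. Then $\tM^\sigma=\{y\in Y~|~\sigma_y=\sigma\}$ is a
union of connected components of $Y$. It is non-empty and contractible by Theorem \ref{main}. So
$\sigma\mapsto\tM^\sigma$ is a $\pi_1(M)$-equivariant bijection from the lifts of finite order to the
connected components of $Y$.

Now $E^\reg$ is the complement of finitely many complex hyperplanes in a vector space, so it is connected.
Therefore $\pi_1(M)$ permutes these components transitively, and each of them is a universal cover of
$E^\reg$. The corollary follows.
\end{proof}

\begin{rem}
One can apply Corollary \ref{eigen} after restricting $\CA$ to any $g$-stable intersection of hyperplanes.
It follows that the arrangement cut by $\CA$ on an eigenspace of $g$ is aspherical, and so are all its
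restrictions. This applies to the reflection arrangement of every group $W_\zeta$, for instance to that of
$G_{31}$ (take $W$ of type $E_8$ and $\zeta=i$). Restrictions of complex reflection arrangements are not
aspherical in general \cite{AmDeRo}.
\end{rem}

\section{Roots of the full twist}

\begin{quotation}
\noindent{\bf Notation:} {\it We keep the notation of \S\ref{secbraid}. We fix $\nu\in\BQ$ and we put
$\zeta=e^{2\pi i\nu}$.}
\end{quotation}

\subsection{Periodic ribbons}
\subsubsection{}
Call a positive integer $n$ {\it admissible} if $\phi^n=1$ and $n\nu\in\BZ$. A $\phi$-ribbon $(I,b)$ is
{\it periodic of slope $\nu$} if
\begin{equation}
\label{root}
(b\phi)^n=(\tw_I^{-1}\tw_S)^{n\nu}
\end{equation}
for some admissible $n$. This property is stable under conjugation. It holds for the solutions of the equation
of the introduction, with $\nu=k/d$.

Let $g\in W\phi$ with $g(\Pi_I)=\Pi_I$. We put
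$$E(I,g)=\{z\in\BC\otimes X_I~|~gz=\zeta z\},\qquad E^\reg(I,g)=E(I,g)\cap M_I,$$
and we denote by $W(I,g)$ the centralizer of $g$ in $N_I$. It acts freely on $E^\reg(I,g)$.

\begin{thm}
\label{periodic}
Let $I\subset S$ and let $g\in W\phi$ with $g(\Pi_I)=\Pi_I$.
\begin{itemize}
\item[(a)] There is a periodic $\phi$-ribbon $(I,b)$ of slope $\nu$ with image $g$ if and only if
$E^\reg(I,g)\ne\emptyset$. Any two of them are conjugate by a pure element of $\Rib(I,I)$, and they satisfy
(\ref{root}) for all admissible $n$.
\item[(b)] Two periodic $\phi$-ribbons $(I,b)$ and $(I',b')$ of slope $\nu$, with images $g$ and $g'$, are
conjugate if and only if there is $u\in W$ such that $u(\Pi_{I'})=\Pi_I$ and $u^{-1}gu=g'$.
\item[(c)] Let $(I,b)$ be as in (a) and let $Z$ be the centralizer of $b\phi$ in $\Rib(I,I)$. The map
$E^\reg(I,g)/W(I,g)\to M_I/N_I$ induces an isomorphism
$$\pi_1\bigl(E^\reg(I,g)/W(I,g)\bigr)\xrightarrow{\ \sim\ }Z .$$
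The subgroup of pure elements of $Z$ is $\pi_1(E^\reg(I,g))$.
\end{itemize}
\end{thm}

\begin{proof}
If $I=S$, then $M_I$ is a point, the only ribbon is $1$, and there is nothing to prove. Assume $I\ne S$.

By Lemma \ref{ribbons}, the map $b\mapsto\sigma=b\phi\cdot\rho_{-2\pi\nu}$ is a bijection from the $\phi$-ribbons
$(I,b)$ with image $g$ to the lifts of $\zeta^{-1}g$ to $\tM_I$. For $n$ admissible, $\sigma^n$ is the element
$(b\phi)^n(\tw_I^{-1}\tw_S)^{-n\nu}$ of $\Rib(I,I)$. So $(I,b)$ is periodic of slope $\nu$ if and only if $\sigma$
has finite order. In that case $\sigma$ has a fixed point. As $\Rib(I,I)$ acts freely, we get $\sigma^n=1$ for all
admissible $n$. The rest of (a) is Corollary \ref{eigen}(a).

The condition in (b) is clearly necessary. If it holds, the lift of $u$ is a reduced ribbon $I\to I'$. It conjugates
$(I,b)$ to a periodic $\phi$-ribbon with image $g'$, and we conclude by (a).

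Let us prove (c). The group $Z$ is the centralizer of $\sigma$ in $\Rib(I,I)$, so it acts freely on $\tM_I^\sigma$.
This space is a universal cover of $E^\reg(I,g)$, whose group of deck transformations consists of the pure elements of
$Z$ (Corollary \ref{eigen}(b)). The image of $Z$ in $N_I$ is contained in $W(I,g)$. Conversely, let $u\in W(I,g)$. Any
lift of $u$ conjugates $\sigma$ to a lift of finite order of $\zeta^{-1}g$. By Corollary \ref{eigen}(a), some lift of
$u$ centralizes $\sigma$. Hence $\tM_I^\sigma/Z=E^\reg(I,g)/W(I,g)$, and (c) follows.
\end{proof}

\subsubsection{}
The fixed points also provide the representatives used in \cite{BrMi,DiMi2}.

\begin{lemma}
\label{positive}
Assume $\nu=k/d$ with $k,d$ positive integers. Every periodic $\phi$-ribbon $(I,b)$ of slope $\nu$ is conjugate to a
positive one $(J,b')$ such that $(b'\phi)^d=(\tw_J^{-1}\tw_S)^k\phi^d$. If $\nu\le1/2$, then $b'$ can be taken reduced.
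\end{lemma}

\begin{proof}
We may assume $I\ne S$. Put $\beta=b\phi$, let $z$ be a fixed point of $\beta\rho_{-2\pi\nu}$ and let $c=\Psi(z)$. We have
$\beta(c(\theta))=c(\theta+2\pi\nu)$. Let $x=c(0)$, a ribbon $I\to J$, and let $b'=x^{-1}b\phi(x)$. We have
$x\le\beta(x)$, so $b'$ is positive. We have $\beta^d(x)=\Delta^{2k}x$, which is the required equation. If $\nu\le1/2$, then
$\beta(x)\le\Delta x$. So $b'$ divides $\bw_J^{-1}\bw_S$, and it is reduced.
\end{proof}

\subsection{The conjectures of Brou\'e, Digne and Michel}
Assume $\nu>0$. A periodic $\phi$-ribbon $(I,b)$ of slope $\nu$ is {\it extendable} if there are $J\subsetneq I$ and
$v\in B_I\cap B^+$ such that $(J,vb)$ is a periodic $\phi$-ribbon of slope $\nu$.

\begin{lemma}
\label{extend}
Let $(I,b)$ be periodic of slope $\nu$, with image $g$. It is non-extendable if and only if $E(I,g)$ is a maximal
$\zeta$-eigenspace.
\end{lemma}

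\begin{proof}
Put $E=E(I,g)$. Suppose $(J,vb)$ is an extension, with image $g'$. Then $g'$ agrees with $g$ on $X_I$. By Theorem
\ref{periodic}(a), it also has a $\zeta$-eigenvector in $M_J$, hence outside $\BC\otimes X_I$. So $E$ is not maximal.

Conversely, suppose $E\subsetneq\ker(g'-\zeta)$ with $g'\in W\phi$. Then $g'g^{-1}$ fixes a point of $M_I$, so
$g'\in W_Ig$. Let $\psi$ be the diagram automorphism of $(W_I,I)$ induced by $b\phi$. It acts on $X_I^\perp$ as $g$ does.
By projection, some element of $W_I\psi$ has a non-zero $\zeta$-eigenvector $z$ in $\BC\otimes X_I^\perp$.

After conjugating by $W_I$, we may assume that the stabilizer of $z$ in $W_I$ is $W_J$, with $J\subsetneq I$. After
multiplying our element by an element of $W_J$, we may assume that it stabilizes $\Pi_J$. Write $\nu=k/d$, and apply Theorem
\ref{periodic}(a) and Lemma \ref{positive} to $(W_I,\psi)$. Up to changing $J$, we get a positive $\psi$-ribbon $(J,v)$ in
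$B_I$ with
$$v\psi(v)\cdots\psi^{d-1}(v)=(\tw_J^{-1}\tw_I)^k .$$
A ribbon with source $I$ is also a ribbon with source any subset of $I$, since this is true for reduced ribbons. So $(J,vb)$ is
a $\phi$-ribbon, and
\begin{equation}
\label{ext}
(vb\phi)^d=(\tw_J^{-1}\tw_I)^k(b\phi)^d .
\end{equation}
Taking $d$ admissible, we see that $(J,vb)$ is periodic of slope $\nu$.
\end{proof}

Equation (\ref{ext}) holds for any prescribed $d$ with $d\nu\in\BZ$. So, for solutions of the equation of the introduction, the
notion of extendability is unchanged if the extension is required to solve that equation as well.

\begin{thm}
\label{conjectures}
Let $W$ be a finite Coxeter group, $\phi$ a diagram automorphism and $\nu$ a positive rational number.
\begin{itemize}
\item[(a)] The non-extendable periodic $\phi$-ribbons of slope $\nu$ form exactly one conjugacy class.
\item[(b)] If $(I,b)$ is one of them, the centralizer of $b\phi$ in $\Rib(I,I)$ is isomorphic to the braid group of $W_\zeta$.
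\end{itemize}
\end{thm}

\begin{proof}
Let $E$ be a maximal $\zeta$-eigenspace. After conjugating, we may assume $C_W(E)=W_I$ for some $I$, so that $E$ is contained in
$\BC\otimes X_I$ and meets $M_I$. The elements of $W\phi$ acting on $E$ by $\zeta$ form a coset of $W_I$, and they normalize $W_I$.
Exactly one of them, say $g$, stabilizes $\Pi_I$. We have $E=E(I,g)$. By Theorem \ref{periodic}(a) and Lemma \ref{extend}, there is
a non-extendable $(I,b)$ with image $g$.

Let $(I',b')$ be a second one, with image $g'$. By Lemma \ref{extend} and Theorem \ref{springer}, there is $u\in W$ with
$uE(I',g')=E$. Then $uW_{I'}u^{-1}=W_I$. Multiplying $u$ by an element of $W_I$, we may assume $u(\Pi_{I'})=\Pi_I$. Now $ug'u^{-1}$
acts on $E$ by $\zeta$ and stabilizes $\Pi_I$, so it is equal to $g$. Theorem \ref{periodic}(b) gives (a).

The same argument, with $(I',g')=(I,g)$, shows that $N_W(E)=W_I\rtimes W(I,g)$. So $W(I,g)\simeq W_\zeta$. By Theorem \ref{springer},
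$E^\reg(I,g)$ is the complement of the reflecting hyperplanes of $W_\zeta$. So (b) follows from Theorem \ref{periodic}(c).
\end{proof}

For $I=\emptyset$, these results read as follows.

\begin{cor}
Let $k,d>0$ and $\zeta=e^{2\pi ik/d}$. The equation $(b\phi)^d=\tw_S^k\phi^d$ has a solution $b\in B$ if and only if some element of
$W\phi$ has a $\zeta$-eigenvector lying on no reflecting hyperplane. The elements $b\phi$ are then all conjugate under $B$. If $g$ is
the image of $b\phi$, then $C_B(b\phi)$ is the braid group of $C_W(g)$.
\end{cor}

\subsection{Good elements}
\subsubsection{}
Fix a chain $S=I_0\supsetneq I_1\supsetneq\cdots\supsetneq I_r=\emptyset$, a positive integer $n$ with $\phi^n=1$, and integers
$a_0,\dots,a_{r-1}$ with $a_j>0$ for $j\ge1$. We put
$$\gamma=\tw_{I_0}^{a_0}\cdots\tw_{I_{r-1}}^{a_{r-1}}\quad\text{and}\quad\nu_j=(a_0+\cdots+a_{j-1})/n .$$
Every $W$-conjugacy class in $W\phi$ contains an element of minimal length whose lift has a power of this form \cite{GeMi,HeNi}.

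We need two facts on parabolic subgroups.
\begin{itemize}
\item[(P1)] Let $x\in B^+$ have support $I$. Then $B_I$ is the smallest parabolic subgroup of $B$ containing $x$ \cite{CGGW}.
\item[(P2)] If $uB_Ju^{-1}=B_I$, then $u=vb$ for a unique $v\in B_I$ and a unique $b\in\Rib(I,J)$ \cite{Pa,Go1,Go2}.
\end{itemize}
We write $I=I_1$ and $\gamma=\gamma'\cdot(\tw_I^{-1}\tw_S)^{a_0}$. Then $\gamma'$ is an element of the same kind for $W_I$, attached to the
chain $I_1\supsetneq\cdots\supsetneq I_r$.

\begin{lemma}
\label{flag}
Let $\chi$ be a diagram automorphism. An element of $B\chi$ commuting with $\gamma$ has the form $vb\chi$, with $v\in B_I$ and
$b\in\Rib(I,\chi(I))$. The images in $W\chi$ of the elements commuting with $\gamma$ are the elements that stabilize all the $X_{I_j}$.
\end{lemma}

\begin{proof}
If $u\chi$ commutes with $\gamma$, it commutes with $\gamma\tw_S^{-a_0}$, which is positive with support $I$. By (P1), we have
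$uB_{\chi(I)}u^{-1}=B_I$. So (P2) gives the first assertion.

Let $\psi$ be the diagram automorphism of $W_I$ induced by $b\chi$. Both $v$ and $b\chi$ commute with $\tw_I^{-1}\tw_S$. So $vb\chi$ commutes
with $\gamma$ if and only if $v\psi$ commutes with $\gamma'$. Every element of $W\chi$ stabilizing $X_I$ is the product of an element of $W_I$ by
the image of some $b\chi$. The second assertion follows by induction on $r$.
\end{proof}

\subsubsection{}
Let $g\in W\phi$ stabilize all the $X_{I_j}$. For $1\le j\le r$, let $E_j(g)$ be the set of vectors
$z\in\BC\otimes(X_{I_j}\cap X_{I_{j-1}}^\perp)$ such that $gz=e^{2\pi i\nu_j}z$ and whose stabilizer in $W_{I_{j-1}}$ is $W_{I_j}$.

\begin{thm}
\label{good}
\begin{itemize}
\item[(a)] An element $g\in W\phi$ is the image of some $\beta\in B\phi$ with $\beta^n=\gamma$ if and only if it stabilizes the $X_{I_j}$ and all the
$E_j(g)$ are non-empty.
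\item[(b)] Two such roots $\beta$ with the same image are conjugate by a pure braid.
\item[(c)] There is an exact sequence
$$1\to\prod_{j=1}^r\pi_1(E_j(g))\to C_B(\beta)\to N\to1,$$
where $N$ is the group of elements of $W$ that commute with $g$ and stabilize the $X_{I_j}$.
\end{itemize}
\end{thm}

\begin{proof}
We use induction on $r$, the case $r=1$ being Theorem \ref{periodic}. By Lemma \ref{flag}, a root of $\gamma$ has the form $\beta=vb\phi$. Let $\psi$ be
the diagram automorphism of $W_I$ induced by $b\phi$. By the uniqueness in (P2), the equation $\beta^n=\gamma$ is equivalent to
$$(b\phi)^n=(\tw_I^{-1}\tw_S)^{a_0}\quad\text{and}\quad v\psi(v)\cdots\psi^{n-1}(v)=\gamma'.$$
The first equation says that $(I,b)$ is periodic of slope $\nu_1$, by Theorem \ref{periodic}(a). It implies $\psi^n=1$. The second one then says that
$v\psi$ is an $n$-th root of $\gamma'$. The image of $\beta$ determines those of $b\phi$ and $v$. It acts on $X_I$ as the image of $b\phi$, and on
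$X_I^\perp$ as the image of $v\psi$. So (a) follows from Theorem \ref{periodic}(a) and induction.

A pure element of $\Rib(I,I)$ centralizes $B_I$. To prove (b), we can therefore first conjugate by such an element so that the two roots have the same $b$,
and then apply induction in $B_I$.

A pure braid commuting with $\beta$ commutes with $\gamma$. So it is a product $p'p''$, with $p'\in B_I$ and $p''\in\Rib(I,I)$, and both factors are pure
since $W_I\cap N_I=1$. Such a product commutes with $\beta$ if and only if $p''$ commutes with $b\phi$ and $p'$ commutes with $v\psi$. By Theorem
\ref{periodic}(c) and induction, the pure elements of $C_B(\beta)$ form the group $\prod_j\pi_1(E_j(g))$.

By Lemma \ref{flag}, the image of $C_B(\beta)$ is contained in $N$, and every element of $N$ has a lift $u$ commuting with $\gamma$. Then $u\beta u^{-1}$ is
an $n$-th root of $\gamma$ with image $g$. By (b), we can multiply $u$ by a pure braid so that it commutes with $\beta$. This proves (c).
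\end{proof}

For elliptic elements of minimal length, the surjectivity in (c) is closely related to a conjecture of Lusztig proved in \cite{HeNi}.

\section{Deligne-Lusztig varieties}
\label{secDL}

\begin{quotation}
\noindent{\bf Hypothesis:} {\it In this section, $W$ is the Weyl group of a connected reductive group $\BG$ over $\bar{\mathbf{F}}_p$, and $\phi$ is induced by an
endomorphism $F$ of $\BG$, a power of which is a Frobenius endomorphism. We assume $\nu>0$.}
\end{quotation}

\subsection{Definitions}
Given a reduced ribbon $\bw:I\to J$, let $\CO(\bw)$ be the variety of pairs of parabolic subgroups of types $I$ and $J$ in relative position $w$. Given a positive
ribbon $b=\bw_1\cdots\bw_m$, let $\CO(b)$ be the fibre product of the $\CO(\bw_j)$. It is a variety of sequences $(P_0,\dots,P_m)$ of parabolic subgroups. Up to a
transitive system of isomorphisms, compatible with concatenation, it does not depend on the decomposition of $b$. This is proved in \cite{De2} for $I=\emptyset$ and
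in \cite{DiMi2} in general.

For a positive $\phi$-ribbon $(I,b)$, the Deligne-Lusztig variety $\mathbf{X}(I,b\phi)$ is the closed subvariety of $\CO(b)$ defined by $P_m=F(P_0)$. The group $\BG^F$
acts on it. When $b$ is reduced, it is one of the varieties $X_{\mathbf{V}}$ of \cite[\S 1.3.2]{BonRou}.

\subsection{Uniqueness and the braid group action}
The morphisms used in the next proof are the cyclic shifts of \cite{BrMi,DiMi2}. What is new is that they connect all the varieties in (a), and the identification of
the group in (b).

\begin{thm}
\label{DL}
Let $(I,b)$ and $(I',b')$ be positive non-extendable periodic $\phi$-ribbons of slope $\nu$.
\begin{itemize}
\item[(a)] There is a $\BG^F$-equivariant universal homeomorphism $\mathbf{X}(I,b\phi)\to\mathbf{X}(I',b'\phi)$.
\item[(b)] The centralizer of $b\phi$ in $\Rib(I,I)$, which is the braid group of $W_\zeta$, acts on $H^*_c(\mathbf{X}(I,b\phi),\BZ_\ell)$ for $\ell\ne p$. This action
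commutes with that of $\BG^F$.
\end{itemize}
\end{thm}

\begin{proof}
We may assume $I\ne S$. Let $\beta=b\phi$, acting on $\CL$, and let $\CL^+=\{x\in\CL~|~x\le\beta(x)\}$. For $x:I\to J$ in $\CL^+$, the ribbon $b_x=x^{-1}b\phi(x)$ is
positive, and we put $\mathbf{X}_x=\mathbf{X}(J,b_x\phi)$. A power of $\beta$ is a positive power of $\Delta$. So every $y\in\CL$ satisfies $y\le\beta^j(x)$ for $j$ large.

A point $\xi\in\mathbf{X}_x$ gives a point $(\xi,F\xi,\dots,F^{j-1}\xi)$ of $\CO(x^{-1}\beta^j(x))$. For $x\le y\le y'\le\beta^j(x)$, that point has a component
$\xi[y,y']\in\CO(y^{-1}y')$. This component is independent of $j$, and $F(\xi[y,y'])=\xi[\beta(y),\beta(y')]$. For $x\le x'$ in $\CL^+$, we thus get a
$\BG^F$-equivariant morphism
$$f_{x,x'}:\mathbf{X}_x\to\mathbf{X}_{x'},\quad\xi\mapsto\xi[x',\beta(x')].$$
These morphisms are compatible with composition.

Choose $j$ such that $\phi^j=1$, $F^j$ is a Frobenius endomorphism, and $x'\le\beta^j(x)$. Then $\mathbf{X}_{\beta^j(x)}=\mathbf{X}_x$, and both composites of $f_{x,x'}$ and
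$f_{x',\beta^j(x)}$ are equal to $F^j$. So $f_{x,x'}$ is finite, radicial and surjective. Hence it is a universal homeomorphism.

By Theorem \ref{conjectures}(a), we have $b'=b_y$ for some ribbon $y:I\to I'$, and $y\in\CL^+$ since $b'$ is positive. Replacing $y$ by $\beta^j(y)$, for a large $j$ with
$\phi^j=1$, we may assume $1\le y$. Then $f_{1,y}$ proves (a).

The set $\CL^+$ is directed, so the $f_{x,x'}$ identify the cohomology groups of all the $\mathbf{X}_x$ with one another. An element $u\in\Rib(I,I)$ commuting with $\beta$
preserves $\CL^+$ and its order, and we have $\mathbf{X}_{ux}=\mathbf{X}_x$ and $f_{ux,ux'}=f_{x,x'}$. So the centralizer acts on this common cohomology. We conclude by Theorem
\ref{conjectures}(b).
\end{proof}

\begin{rem}
The same proof applies to extendable ribbons, with Theorem \ref{periodic} in place of Theorem \ref{conjectures}. The variety then depends, up to universal homeomorphism, only on
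$\nu$ and on the $W$-orbit of $(\Pi_I,g)$, and $\pi_1(E^\reg(I,g)/W(I,g))$ acts on its cohomology.
\end{rem}

\begin{rem}
For $\nu\le1/2$, Eteve \cite{Et} exhibits one non-extendable periodic element for which the derived endomorphism algebra of the Deligne-Lusztig complex is concentrated in degree
$0$. He observes that Conjecture (A) would extend this to all non-extendable periodic elements of that slope. By Theorem \ref{conjectures}(a), this extension is now unconditional.
\end{rem}

\end{document}
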